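\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{cond}{Condition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\HS}{\mathrm{HS}}

\title{Assumption-Free Rank Inference at the Sharp Detection Threshold\\ with Application to Large Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Existing tests for the rank of a network need conditions on the unknown mean matrix, such as block structure, strong eigenvalues, flat eigenvectors or growing degrees. We show that valid inference needs none of them. For every network size and every edge probability matrix of rank $K$, a count of negative Bethe--Hessian eigenvalues at a data-driven parameter exceeds $K$ with probability at most $\alpha$, once the parameter is kept above a constant depending only on $K$, $\alpha$ and a margin $\ep$. The same count detects every eigenvalue $d_k$ with $|d_k|>(1+2\ep)\sqrt{d_1}$ above that constant, under a single sparsity condition. Under this condition the constant can be dropped. The result then covers bounded and polynomially growing degrees, mixed memberships and arbitrary degree heterogeneity, and the threshold $|d_k|/\sqrt{d_1}=1$ is minimax sharp for every null rank. We also treat general low rank plus noise matrices. The proofs rest on an expansion along non-backtracking walks stopped at their first self-intersection, which gives error bounds free of the dimension.
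\end{abstract}

\section{Introduction}

Networks and many other large data sets are recorded as matrices, and are commonly modeled as a low rank mean matrix $H$ plus independent noise. The rank $K$ of $H$ is the number of communities or latent dimensions, and most methods of analysis take it as an input. This paper concerns the testing problem
\begin{equation}\label{eq:hyp}
H_0: K\le K_0\quad\text{vs.}\quad H_1: K>K_0
\end{equation}
and the estimation of $K$.

Han, Yang and Fan \cite{HYF} sought a universal solution, one that is not tied to a particular block model. Their residual subsampling statistic is asymptotically normal when $K=K_0$, under conditions on $H$. The eigenvectors must have entries of order $n^{-1/2}$, the degrees must grow at least logarithmically, and every nonzero eigenvalue must be nearly as large as the maximal expected degree. Their power guarantee needs a further condition, which fails for two symmetric communities. This leaves two basic questions. Is there a useful test that is valid for \emph{every} mean matrix of rank at most $K_0$? Can such a test reach the detection threshold?

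We answer both questions affirmatively for networks with independent edges, the second under a sparsity condition. Write $d_1,\dots,d_K$ for the nonzero eigenvalues of $H$ in decreasing magnitude. Our statistic $\widehat K$ counts negative eigenvalues of two Bethe--Hessian matrices.
\begin{itemize}
\item Theorem \ref{thm:size} bounds $\PP(\widehat K>K)$ for all $n$ and all $H$, by a quantity that does not involve $n$. It gives a finite-sample level $\alpha$ test of \eqref{eq:hyp} and a lower confidence bound for $K$.
\item Theorem \ref{thm:power} shows that $\widehat K$ counts the eigenvalues with $d_k^2>d_1$, up to an arbitrarily small margin. This is the Kesten--Stigum threshold. For positive semidefinite $H$ of bounded rank, the only requirement is $\max_{ij}H_{ij}\to0$, at any rate.
\item Theorem \ref{thm:general} treats general data matrices, and Theorem \ref{thm:lower} records that the threshold cannot be lowered for any $K_0$.
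\end{itemize}

Much of the literature on \eqref{eq:hyp} assumes a block structure. Tracy--Widom tests for dense stochastic block models (SBM) were given in \cite{BS,Lei}. For $K_0=1$ in the degree corrected mixed membership (DCMM) model, the signed quadrilateral test of \cite{JKL} is consistent when $|d_2|/\sqrt{d_1}\to\infty$, which is the optimal rate. Larger $K_0$ is treated by goodness-of-fit statistics in \cite{JKLW,JKTW}, under conditions that allow the memberships to be estimated. Among model-free methods, the eigengap test of \cite{WDZLT} needs $n^{1/3}\max_{ij}H_{ij}/K^2\to\infty$, and the cross-validated eigenvalues of \cite{CRRY} test a different null hypothesis, about a sample eigenvector. These guarantees are asymptotic. We know of no earlier test with nontrivial power whose level is guaranteed over the whole of $H_0$.

The closest work concerns the Bethe--Hessian. The idea of counting its negative eigenvalues, with the square root of the non-backtracking spectral radius as parameter, is due to Saade, Krzakala and Zdeborov\'a \cite{SKZ}. We add only a margin and a floor to that parameter. Consistency with growing degrees was proved in \cite{LL,HXCB}. The sharp threshold was proved for SBMs with fixed parameters and a common expected degree $d$, by Stephan and Zhu \cite{SZ} for $d\ge2$ and by Dong and McKenzie \cite{DM} for $d>1$. These two papers build on the non-backtracking spectral theorem of \cite{BLM}, whose extension in \cite{SM} needs expected degrees $n^{o(1)}$ and eigenvector entries $n^{-1/2+o(1)}$. The bound of \cite{BBK} allows larger degrees, but is expressed through the maximal expected degree, which can be far above $d_1$.

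Our analysis uses neither high traces nor local approximation by trees. We expand a solution of the non-backtracking equations until the walk first meets itself. The stopped walks have no repeated edge, so second moments of the entries suffice to bound the resulting operator. Several ingredients have precedents. Self-avoiding walks were used for community detection in \cite{Mas}, and test vectors built from non-backtracking walks were used for the Bethe--Hessian in \cite{MRW}. Expansions organized by self-intersections go back to the lace expansion \cite{BrS}. Orthogonality of monomials was applied to characteristic polynomials in \cite{BCG} and in \cite{MR}, where it bounds the non-backtracking radius up to a constant factor. The weighted Ihara--Bass relation is from \cite{WF}, and the continuity argument that turns it into positivity is standard; see \cite{FM,BBK}.

Section \ref{sec:model} gives the model and the motivation. Section \ref{sec:main} presents the test and the results. All proofs are in the Appendix.

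\subsection{Notations}
The letters $C$ and $c$ denote positive absolute constants that may change from line to line. For a matrix $A$, we write $\|A\|$ for the spectral norm, $\|A\|_{2,\infty}$ for the largest Euclidean norm of a row, and $\rho(A)$ for the spectral radius. We write $A\succeq A'$ if $A-A'$ is positive semidefinite. For a vector $v$, the entrywise square is $v^2$.

\section{Model setting and motivation}\label{sec:model}

\subsection{Model setting}
We observe a symmetric $n\times n$ matrix $X$ with zero diagonal and independent entries above the diagonal. Selfloops, if present, are discarded. There is a symmetric matrix $H$ of rank $K\ge1$ such that
\[
\E X_{ij}=H_{ij}\quad(i\ne j),\qquad H=V\diag(d_1,\dots,d_K)V^T,\qquad V^TV=I_K .
\]
Put $W=X-\E X$, and define
\[
q_i=\sum_{j=1}^nH_{ij}^2,\qquad q=\max_iq_i,\qquad K_\pm(t)=\#\{k:\pm d_k>t\}.
\]
In the \emph{network model}, all entries of $X$ and $H$ lie in $[0,1]$. In that case we may take $d_1=\|H\|$. With Bernoulli entries, this model contains the SBM, the DCMM model and all generalized random dot product graphs.

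\subsection{Motivation}
For a symmetric matrix $x$ with zero diagonal and entries in $(-1,1)$, its Bethe--Hessian $M(x)$ is given by
\[
M(x)_{ii}=1+\sum_j\frac{x_{ij}^2}{1-x_{ij}^2},\qquad M(x)_{ij}=-\frac{x_{ij}}{1-x_{ij}^2}\quad(i\ne j).
\]
If $X$ is an adjacency matrix with degree matrix $D$ and $r>1$, then
\[
(r^2-1)M(\pm X/r)=(r^2-1)I\mp rX+D .
\]

A residual-based test must estimate $H$, and this is where strong eigenvalues are needed. Counting negative eigenvalues avoids that step. Roughly, $M(X/r)\approx M(W/r)-H/r$. If $M(W/r)$ is positive definite, the right side has at most $K_+(0)$ negative eigenvalues, however weak or close together the eigenvalues of $H$ are.

There are two obstacles. First, positivity must be proved down to $r=(1+\ep)\sqrt{d_1}$ with no loss depending on $n$ or on the degrees. Second, $H$ may contain hubs with large $q_i$. For such $H$ the approximation breaks down, positivity can fail, and the natural estimate of $d_1$ can be much too small. The stopped expansion removes the first obstacle. For the second, we use the fact that the diagonal of $M(X/r)$ exceeds that of $M(W/r)$ by about $q_i/r^2$. This surplus is large exactly at the hubs, and it pays for a rescaling that makes them harmless. The rescaling appears only in the proof.

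\section{Rank inference via the Bethe--Hessian}\label{sec:main}

\subsection{A universal test}
The non-backtracking matrix $B(X)$ acts on vectors indexed by ordered pairs of distinct nodes, by $(B(X)z)_{ij}=X_{ij}\sum_{l\ne i,j}z_{jl}$. For $r>1$, let $\nu_\pm(r)$ be the number of negative eigenvalues of $M(\pm X/r)$, and let $\widehat K(r)=\nu_+(r)+\nu_-(r)$. Given a margin $\ep\in(0,1]$ and a floor $r_0\ge1$, set
\[
\hat r=(1+\ep)\max\Big\{\sqrt{\rho(B(X))},\,r_0\Big\},\qquad \widehat K=\widehat K(\hat r).
\]
We reject $H_0$ when $\widehat K>K_0$. The first theorem controls the size.

\begin{theorem}\label{thm:size}
In the network model, for every $n$, every $H$, every $\ep\in(0,1]$ and every $r_0\ge1$,
\[
\PP\big(\widehat K(r)>K\text{ for some }r\ge\hat r\big)\le\Big(\frac{2K}{\ep}\Big)^{C}\Big(\frac{\min\{1,\sqrt q\}}{r_0}\Big)^{1/16}.
\]
\end{theorem}

The second theorem identifies the eigenvalues that are counted.

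\begin{theorem}\label{thm:power}
In the network model, let $\tau=\max\{\sqrt{d_1},r_0\}$ and $\chi=q/\tau^2$. For every $\kappa\ge\ep$,
\[
\#\{k:|d_k|>(1+2\kappa)\tau\}\ \le\ \widehat K\ \le\ \#\{k:|d_k|>\tau\}
\]
with probability at least $1-(2K/\ep)^C\{(\chi/\tau^2)^{1/32}+\chi/\kappa\}$.
\end{theorem}

Taking $\kappa=\ep$ and choosing the floor gives the following.

\begin{corollary}\label{cor:test}
There is an absolute constant $C_*$ such that, for $K_0\ge1$, $\alpha\in(0,1)$ and $r_0=(2K_0/(\ep\alpha))^{C_*}$,
\[
\sup_{n}\ \sup_{H:\,\mathrm{rank}(H)\le K_0}\PP(\widehat K>K_0)\le\alpha
\]
in the network model. If $K>K_0$ and $|d_{K_0+1}|>(1+2\ep)\max\{\sqrt{d_1},r_0\}$, the same test has power at least $1-(2K/\ep)^C\chi^{1/32}$.
\end{corollary}

\subsection{Remarks on the conditions}
Theorem \ref{thm:size} places no condition on $H$. The constant $C_*$ is effective, but we have not computed it and our proof would make it large. It is not needed for asymptotic use. For fixed $K_0$ and $\ep$, any sequence $r_0\to\infty$ makes the size tend to zero uniformly over $H_0$. The choice $r_0=1$ suffices when $q\to0$, and also when $\chi\to0$, by Theorem \ref{thm:power}.

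Some floor is needed in general. Let $H$ equal $1/2$ on an $8\times8$ block and zero elsewhere. With a positive probability not depending on $n$, the edges form two disjoint $4$-cliques. Then $\widehat K\ge2>K$ if $r_0=1$ and $\ep<0.4$.

The condition $\chi\to0$ for sharp power is a weak form of sparsity.

\begin{example}
If $H$ is positive semidefinite, then $q_i\le d_1H_{ii}$, so $\chi\le\max_iH_{ii}$. If $H_{ij}\le\vartheta_i\vartheta_j$ and $d_1\ge c\|\vartheta\|^2$, as in the usual DCMM setting with degree parameters $\vartheta_i$, then $\chi\le\max_i\vartheta_i^2/c$. Neither bound involves the smallest degree, the ratio of degrees, the memberships or an eigengap.
\end{example}

For dense networks $\chi$ is typically of constant order. Letting $\kappa\to\infty$ slowly then shows that, for bounded $K$ and fixed $\ep$ and $r_0$, the power tends to one whenever $|d_{K_0+1}|/\sqrt{d_1}\to\infty$. We do not obtain the sharp constant in that case. In contrast with size, power is impossible without some restriction on $H$.

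\begin{example}
Let nodes $1$ and $2$ be hubs with $H_{2j}=1/2$ and $H_{1j}=(1+\sigma_j)/2$ for $j\ge3$, and let all other pairs have probability zero. For independent uniform signs $\sigma_j$, with probability tending to one, $K=4$ and $|d_4|/\sqrt{d_1}$ is of order $n^{1/4}$. Averaged over the signs, however, the network has exactly the law it has under the rank two matrix with $H_{1j}=1/2$. Every level $\alpha$ test of $K\le2$ therefore has average power at most $\alpha$.
\end{example}

\subsection{Estimation of $K$}
Apply the test of Corollary \ref{cor:test} for $K_0=1,2,\dots$ and stop at the first acceptance. The result exceeds $K$ only if the test with $K_0=K$ rejects. It is therefore a lower confidence bound for $K$ with coverage at least $1-\alpha$, for every $n$ and $H$. For point estimation, Theorem \ref{thm:power} gives the following.

\begin{corollary}\label{cor:est}
In the network model take $r_0=1$. Suppose that $q/d_1\to0$, that $K/\ep\le(d_1/q)^{c}$ for a sufficiently small absolute constant $c$, and that $|d_K|>(1+2\ep)\sqrt{d_1}$. Then $\PP(\widehat K=K)\to1$.
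\end{corollary}

When $q/d_1$ decays polynomially in $n$, the rank may thus grow, and the margin may shrink, as a small power of $n$.

\subsection{General low rank data matrices}
Both network theorems are derived from a result that allows signed entries and a general variance profile.

\begin{cond}\label{c1}
$|X_{ij}|\le1$ and $|W_{ij}|\le1$ for all $i,j$.
\end{cond}

\begin{cond}\label{c2}
The symmetric matrix $\Sigma$ and the positive vector $\vartheta$ satisfy $\max\{\E X_{ij}^2,H_{ij}^2\}\le\Sigma_{ij}\le\vartheta_i\vartheta_j$ for all $i,j$.
\end{cond}

\begin{theorem}\label{thm:general}
Assume Conditions \ref{c1} and \ref{c2}. Let $\ep\in(0,1]$ and $R\ge(1+\ep)\max\{1,\|\Sigma\|^{1/2}\}$, and put
\[
N=K+\frac{\|\vartheta\|^2}{R^2}+\frac{20}{\ep},\qquad
\delta=\frac{\max\{\|\vartheta\|_\infty,q^{1/4}\}}{R},\qquad
\mu=\frac q{R^2}+\frac{\|\Sigma\|_{2,\infty}(\sum_iq_i^2)^{1/2}}{R^4}.
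\]
\begin{itemize}
\item[(i)] With probability at least $1-N^C\delta^{1/8}$, for all $r\ge R$ and both signs, the matrix
\[
M(\pm X/r)-\frac{1}{2r^2}\diag(q_1,\dots,q_n)
\]
has at most $K_\pm((1-\ep)r)$ nonpositive eigenvalues. The same then holds for $M(\pm X/r)$.
\item[(ii)] Let $\kappa\ge\ep$. With probability at least $1-N^C(\delta^{1/8}+\mu/\kappa)$, we have $\nu_\pm(r)\ge K_\pm((1+\kappa)r)$ for all $r\ge R$ and both signs.
\end{itemize}
\end{theorem}

The statements are simultaneous in $r$, so $r$ may depend on the data. As an illustration, suppose $\Sigma_{ij}=\sigma^2$ with $n\sigma^2\to\infty$, let $K$ and $\ep$ be fixed, and take $R=(1+\ep)\sigma\sqrt n$. Then $\delta\to0$, so $\widehat K(R)\le K$ with probability tending to one. Moreover $\mu\le2q/R^2$. If $q=o(n\sigma^2)$, every eigenvalue with $|d_k|>(1+\ep)^2\sigma\sqrt n$ is counted. Rectangular matrices are covered by the usual symmetric dilation, as in \cite{HYF}.

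\subsection{Why the threshold cannot be lowered}
The matching lower bound follows from a standard second moment calculation, as in \cite{MNS}. We include it for completeness.

\begin{theorem}\label{thm:lower}
Fix $K_0\ge1$ and $\beta\in(0,1)$, and let $1\le d=o(n)$. There are Bernoulli network models of rank $K_0$, with $d_1=d$ and $q/d_1\to0$, having the following property. Any sequence of tests whose type I error under these models tends to zero has power tending to zero against some models of rank $K_0+1$ with $d_1/d\to1$, $q/d_1\to0$ and $d_{K_0+1}^2/d_1\to\beta$.
\end{theorem}

This is a minimax statement. Particular alternatives can be detectable below the threshold.

\appendix
\section{Proof of the main results}

\subsection{Outline of the proof}
Sections \ref{sec:lasso}--\ref{sec:inv} study the noise. We expand along stopped walks, bound the terms by orthogonality, and invert the resulting equation. Sections \ref{sec:signal} and \ref{sec:gen} add the signal and prove Theorem \ref{thm:general}. The remaining sections prove the network theorems.

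Until the end of Section \ref{sec:gen} we work in the setting of Theorem \ref{thm:general}, and \emph{$A\lesssim A'$ means $A\le N^CA'$}. We may assume $\delta\le N^{-C_0}$ for a large absolute constant $C_0$, since otherwise the theorem is trivial. Put
\[
x=X/R,\quad w=W/R,\quad h=H/R,\quad S=\Sigma/R^2,\quad \phi=\vartheta/R,\quad m_a=q_a/R^2,\quad\theta=1-1/N .
\]
The assumptions give
\begin{gather*}
|x_{ab}|,|w_{ab}|\le1/R\le\theta,\qquad h_{ab}^2,\ \E x_{ab}^2,\ \E w_{ab}^2\le S_{ab}\le\phi_a\phi_b,\\
\|S\|\le\theta^2,\qquad\|\phi\|^2\le N,\qquad\phi_a\le\delta,\qquad m_a/R^2\le\delta^4 .
\end{gather*}
For $j\ge2$ we have $(S^j)_{ab}\le\phi_a\phi_b\,\phi^TS^{j-2}\phi$. Hence
\begin{equation}\label{eq:S1}
(S^j)_{ab}\le16N\theta^{2j}\phi_a\phi_b\qquad(j\ge1),
\end{equation}
and, for $j\ge0$ and any unit vector $v$,
\begin{equation}\label{eq:S2}
(S^j\phi)_a\lesssim\theta^{2j}\phi_a,\qquad(S^jv^2)_a\lesssim\theta^{2j}(v_a^2+\delta\phi_a).
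\end{equation}
We use the parameter $\zeta\in[-1,1]$, which will be $\pm R/r$. Write $\omega=\zeta w$ and $M=M(\omega)$. Every $\sup$ below is over $\zeta$. If $F=\sum_\ell\zeta^\ell F_\ell$ takes values in a normed space, Minkowski's inequality shows that
\begin{equation}\label{eq:sup}
\E\|F_\ell\|^2\lesssim(\ell+1)\theta^{2\ell}A\ \text{ for all }\ell\quad\Longrightarrow\quad\E\sup\|F\|^2\lesssim A .
\end{equation}

\subsection{The lasso expansion}\label{sec:lasso}
Consider vectors $\xi=(y,z)$, where $y$ is indexed by nodes and $z$ by ordered pairs of distinct nodes. Write $e_a$ and $e_{ab}$ for the coordinate vectors. For $u\in\mathbb R^n$, the expression $u^T\xi$ means $u^Ty$. We use the norms
\[
\|y\|_\phi^2=\sum_a\phi_ay_a^2,\qquad\|\xi\|_\phi^2=\sum_a\phi_a\Big(y_a^2+\sum_bz_{ab}^2\Big).
\]
The associated operator, dual and Hilbert--Schmidt norms are denoted by $\|\cdot\|_\phi$, $\|\cdot\|_*$ and $\|\cdot\|_\HS$.

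Given $y\in\mathbb R^n$, define $\xi(y)=(y,z)$ by
\begin{equation}\label{eq:z}
z_{ab}=\frac{\omega_{ab}(y_b-\omega_{ab}y_a)}{1-\omega_{ab}^2}.
\end{equation}
With $f=My$, direct substitution gives
\begin{equation}\label{eq:sys}
y_a=f_a+\sum_bz_{ab},\qquad z_{ab}=\omega_{ab}(y_b-z_{ba}).
\end{equation}
Conversely, \eqref{eq:sys} implies \eqref{eq:z} and $f=My$. When $f=0$, eliminating $y$ turns \eqref{eq:sys} into $z=B(\omega)z$, and each of $y,z$ determines the other linearly. This algebra holds for any symmetric weights in $(-1,1)$. It yields the weighted Ihara--Bass relation: for $r>1$,
\begin{equation}\label{eq:IB}
M(X/r)\text{ is singular}\iff r\text{ is an eigenvalue of }B(X).
\end{equation}

For a walk $\gamma=(a_0,\dots,a_\ell)$ in the complete graph, let $\omega_\gamma$ be the product of $\omega$ along its steps, and define $w_\gamma$ and $S_\gamma$ likewise. A \emph{path} is a walk with distinct nodes. A \emph{lasso} is a walk in which $a_0,\dots,a_{\ell-1}$ are distinct and $a_\ell=a_j$ for some $j\le\ell-3$. Its \emph{tail} is $(a_0,\dots,a_j)$ and its \emph{loop} is $\gamma^\circ=(a_j,\dots,a_\ell)$. For $\ell\ge1$ put
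\[
E_\gamma=(e_{a_0}+e_{a_0a_1})(e_{a_\ell}-e_{a_\ell a_{\ell-1}})^T .
\]
Two properties follow from the definition.
\begin{itemize}
\item[(E1)] If $\gamma'$ starts where $\gamma$ ends and does not begin by reversing the last step of $\gamma$, then $E_\gamma E_{\gamma'}=E_{\gamma\gamma'}$, where $\gamma\gamma'$ is the concatenation. Otherwise $E_\gamma E_{\gamma'}=0$.
\item[(E2)] $\langle E_\gamma,E_{\gamma'}\rangle_\HS=0$ unless the walks have the same first node $b$ and the same last node $a$. In that case its modulus is at most $4\phi_b/\phi_a$.
\end{itemize}
Define the lasso operator and the path operator by
\[
L=\sum_{\text{lassos }\gamma}\omega_\gamma E_\gamma,\qquad
Pf=\sum_af_ae_a+\sum_{\text{paths }\gamma,\ \ell\ge1}\omega_\gamma f_{a_\ell}(e_{a_0}+e_{a_0a_1}).
\]
Write $L=\sum_\ell\zeta^\ell L_\ell$ and $P=\sum_\ell\zeta^\ell P_\ell$.

\begin{lemma}\label{lem:exp}
For every $y\in\mathbb R^n$, we have $\xi(y)=PMy+L\,\xi(y)$.
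\end{lemma}

\begin{proof}
By \eqref{eq:sys},
\[
y_b-z_{ba}=f_b+\sum_{i\ne a,b}\omega_{bi}(y_i-z_{ib}).
\]
Start from $z_{ab}=\omega_{ab}(y_b-z_{ba})$ and substitute this identity repeatedly. Stop expanding a term as soon as its walk revisits a node. The process ends within $n$ steps. Each path starting with $(a,b)$ contributes $\omega_\gamma f_{a_\ell}$, and each lasso starting with $(a,b)$ contributes $\omega_\gamma(y_{a_\ell}-z_{a_\ell a_{\ell-1}})$. This proves the claim in coordinate $(a,b)$. Summing over $b$ and adding $f_a$ proves it in coordinate $a$.
\end{proof}

\subsection{Second moment bounds}
For $v\in\mathbb R^n$, let $y^v$ be the node part of $Pv$. Reversing paths shows that $u^TPf=(y^u)^Tf$.

\begin{lemma}\label{lem:mom}
Let $u,v$ be deterministic Euclidean unit vectors. Then:
\begin{itemize}
\item[(a)] $\E\|L_\ell\|_\HS^2\lesssim\ell\theta^{2\ell}$.
\item[(b)] $\E\sup|u^TPv-u^Tv|^2\lesssim\delta^2$.
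\item[(c)] $\E\sup\|Pv\|_\phi^2\lesssim\delta$ and $\E\sup\|u^TL\|_*^2\lesssim\delta$.
\item[(d)] $\E\sup\|\xi(y^v)\|_\phi^2\lesssim\delta$ and $\E\sup\sum_am_a(y^v_a)^2\lesssim\mu$.
\item[(e)] If each $\eta_a$ is a function of row $a$ of $w$, then
\[
\E\sup\|P\,\diag(\eta)\|_\HS^2\lesssim\Xi(\eta):=\sum_a\E\Big[\eta_a^2\Big(1+\sum_bw_{ab}^2\frac{\phi_b}{\phi_a}\Big)\Big].
\]
\end{itemize}
\end{lemma}

\begin{proof}
Paths and lassos have no repeated edge. For two such walks, $\E w_\gamma w_{\gamma'}$ vanishes unless they have the same edges, and is then at most $S_\gamma$. A path is determined by its edges and its first node. A lasso is determined, up to the direction of its loop, by its edges and either its first or its last node.

These facts, with (E2), \eqref{eq:S1} and \eqref{eq:S2}, give
\begin{align*}
\E\|L_\ell\|_\HS^2&\le8\sum_{j\le\ell-3}\sum_{a,b}\frac{\phi_b}{\phi_a}(S^j)_{ba}(S^{\ell-j})_{aa}\lesssim\ell\theta^{2\ell},\\
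\E\|u^TL_\ell\|_*^2&\le8\sum_{j\le\ell-3}\sum_{a,b}\frac{u_b^2}{\phi_a}(S^j)_{ba}(S^{\ell-j})_{aa}\lesssim\ell\theta^{2\ell}\delta,\\
\E(u^TP_\ell v)^2&\le2(u^2)^TS^\ell v^2\lesssim\theta^{2\ell}\delta^2\qquad(\ell\ge1),\\
\E\|P_\ell v\|_\phi^2&\le2\phi^TS^\ell v^2\lesssim\theta^{2\ell}\delta .
\end{align*}
By \eqref{eq:sup}, this proves (a)--(c). The second bound in (d) follows in the same way from
\[
\E\sum_am_a(P_\ell v)_a^2\le m^TS^\ell v^2\le\|S^\ell m\|_\infty\lesssim\theta^{2\ell}\mu .
\]
Here we used $\|S^\ell m\|_\infty\le\|S\|_{2,\infty}\|S\|^{\ell-1}\|m\|$ for $\ell\ge1$.

For the first bound in (d), fix $a\ne b$. Let $F_0,\dots,F_3$ be the sums of $\omega_\gamma v_{a_\ell}$ over the following paths, with length zero allowed:
\begin{itemize}
\item[] $F_0$: paths from $a$ that avoid $b$;
\item[] $F_1$: paths from $b$ that do not begin with a step to $a$;
\item[] $F_2$: paths from $b$ that avoid $a$;
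\item[] $F_3$: paths from $a$ that visit $b$ later than the first step.
\end{itemize}
None of these sums depends on $w_{ab}$. We have $y^v_b=F_1+\omega_{ab}F_0$ and $y^v_a=F_0+\omega_{ab}F_2+F_3$, so
\[
y^v_b-\omega_{ab}y^v_a=F_1-\omega_{ab}^2F_2-\omega_{ab}F_3 .
\]
The coefficient of $\zeta^\ell$ in each of $F_1,F_2,F_3$ has second moment at most $\sum_{j=0}^\ell\theta^{2j}(S^{\ell-j}v^2)_b$, because $(S^j)_{ab}\le\theta^{2j}$. By \eqref{eq:S2} and \eqref{eq:sup}, $\E\sup F_i^2\lesssim v_b^2+\delta\phi_b$ for $i=1,2,3$. Since $1-\omega_{ab}^2\ge1/N$, formula \eqref{eq:z} and independence give
\[
\E\sup z_{ab}^2\lesssim\phi_a\phi_b(v_b^2+\delta\phi_b).
\]
Multiply by $\phi_a$, sum over $a$ and $b$, and use (c) for the node part.

For (e), condition on row $a$. A path of length $\ell\ge1$ ending at $a$ is a path avoiding $a$ followed by one edge $ba$. Orthogonality therefore gives
\[
\E\big[\|P_\ell e_a\|_\phi^2\mid\text{row }a\big]\le2\sum_b(S^{\ell-1}\phi)_bw_{ab}^2\lesssim\theta^{2\ell}\sum_b\phi_bw_{ab}^2 .
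\]
Also $\|P_0e_a\|_\phi^2=\phi_a$. Now use $\|P_\ell\diag(\eta)\|_\HS^2=\sum_a\eta_a^2\|P_\ell e_a\|_\phi^2/\phi_a$ and \eqref{eq:sup}.
\end{proof}

\subsection{Inverting $I-L$}\label{sec:inv}
The operator $L$ has bounded norm, but it need not be a contraction. We invert $I-L$ by summing the walks that run repeatedly around one loop. All other products of short lassos contain two cycles, and the next lemma shows that they are negligible.

Fix $k\ge3$, and call a lasso \emph{short} if its length is at most $k$. A \emph{double lasso} is an ordered pair $(\gamma,\gamma')$ of short lassos with $E_\gamma E_{\gamma'}\ne0$ and $\gamma'\ne\gamma^\circ$. We identify it with the walk $\gamma\gamma'$. The \emph{excess} of a graph is its number of edges minus its number of nodes.

The graph of a double lasso has excess at least one. Indeed, suppose it had only one cycle. Then $\gamma'$ would start on its own loop, so its tail would have length zero. As it cannot backtrack, it would equal $\gamma^\circ$.

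\begin{lemma}\label{lem:count}
Consider ordered pairs of short lassos, or ordered pairs of double lassos, with a common first node $b$ and a common last node $a$. Let $\mathcal G$ be the union of their graphs. The sum of $(\phi_b/\phi_a)\prod_{e\in\mathcal G}S_e$, over all $a,b$ and all such pairs for which $\mathcal G$ has excess $t$, is at most $(Nk)^{C(t+1)}\delta^{2t}$.
\end{lemma}

\begin{proof}
The graph $\mathcal G$ is connected, and each node other than $b$ has degree at least two. If one of the constituent lassos has a tail of positive length, then $a$ has degree at least three. Otherwise $a=b$ and this node lies on a cycle. Hence the integers
\[
n_i=\deg(i)+\mathbf 1\{i=b\}-\mathbf 1\{i=a\}
\]
satisfy $n_i\ge2$ and $\sum_i(n_i-2)=2t$.

Mark the first and last nodes of the constituent lassos, and all nodes of degree other than two. At most $2t+4$ nodes are marked. They cut $\mathcal G$ into at most $3t+4$ chains, which may be closed. Each lasso is a union of chains, so each chain has length at most $k$.

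Up to relabeling nodes, the pair is determined by the following data: the number of marked nodes, which is at most $4k$; the endpoints and length of each chain; and, for each of at most four lassos, its set of chains, its first node and its direction. The number of classes is therefore at most
\[
4k\,(16k^3+1)^{3t+4}\,2^{4(3t+4)}(8k)^4\le k^{C(t+1)}.
\]

Within a class, sum over all labels, dropping the requirement that they be distinct. By \eqref{eq:S1}, a chain with end labels $i$ and $j$ contributes at most $16N\phi_i\phi_j$ after summing over its interior labels. A marked node $i$ then contributes $\sum_l\phi_l^{n_i}\le N\delta^{n_i-2}$. The total for the class is at most $(16N)^{3t+4}N^{2t+4}\delta^{2t}$.
\end{proof}

\begin{lemma}\label{lem:inv}
There is an event $\Omega$ with $\PP(\Omega^c)\lesssim\delta^{1/8}$ on which, for all $\zeta\in[-1,1]$, the matrix $M$ is positive definite and
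\begin{equation}\label{eq:res}
\|\xi(M^{-1}f)\|_\phi\le2\delta^{-1/4}\|Pf\|_\phi\qquad\text{for all }f\in\mathbb R^n .
\end{equation}
\end{lemma}

\begin{proof}
Take $k=3+\lceil2N\log(1/\delta)\rceil$. Every fixed power of $k$ is $\lesssim\delta^{-1/8}$. Split $L=L^{\le}+L^{>}$ into short and long lassos. By Lemma \ref{lem:mom}(a),
\[
\E\sup\|L^>\|_\HS\lesssim\sum_{\ell>k}\sqrt\ell\,\theta^\ell\lesssim\theta^{k/2}\le\delta .
\]
Define
\[
\widetilde L=\sum_{j\ge0}\ \sum_{\gamma\text{ short}}\omega_\gamma\omega_{\gamma^\circ}^jE_\gamma,\qquad
\mathcal E=\sum_{j\ge0}\ \sum_{(\gamma,\gamma')\text{ double}}\omega_\gamma\omega_{\gamma^\circ}^j\omega_{\gamma'}E_{\gamma\gamma'} .
\]
Both series converge, since $|\omega_{ab}|\le\theta$. From (E1) and $E_\gamma E_{\gamma^\circ}=E_\gamma$ we get $\widetilde LL^\le=\widetilde L-L^\le+\mathcal E$. Consequently
\begin{equation}\label{eq:par}
(I+\widetilde L)(I-L)=I-\mathcal E-(I+\widetilde L)L^> .
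\end{equation}

For each $j$, group the terms of $\widetilde L$ or $\mathcal E$ by the lengths of $\gamma$, $\gamma^\circ$ and, where present, $\gamma'$. There are at most $k^3$ groups, and each is a power of $\zeta$ times its value at $\zeta=1$. Expand the squared Hilbert--Schmidt norm of one group. For $i\ge1$ we have $|\E w_e^i|\le\theta^{(i-2)_+}S_e$, and an edge of $\gamma^\circ$ occurs at least $j+1$ times. So the product of two coefficients has expectation at most $2\theta^j\prod_{e\in\mathcal G}S_e$ in modulus. By (E2) and Lemma \ref{lem:count}, the second moment of the norm of the group is at most
\[
8\theta^j\sum_{t\ge t_0}(Nk)^{C(t+1)}\delta^{2t},
\]
where $t_0=0$ for $\widetilde L$ and $t_0=1$ for $\mathcal E$. The ratio of this geometric series is at most $1/2$, by the choice of $C_0$. Taking square roots and summing over groups and over $j$ gives
\[
\E\sup\|\widetilde L\|_\HS\le(Nk)^C\lesssim\delta^{-1/8},\qquad\E\sup\|\mathcal E\|_\HS\le(Nk)^C\delta\lesssim\delta^{7/8}.
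\]

Let $\Omega$ be the event that, for all $\zeta$,
\[
1+\|\widetilde L\|_\HS\le\delta^{-1/4},\qquad\|\mathcal E\|_\HS\le1/4,\qquad\|L^>\|_\HS\le\delta^{1/4}/4 .
\]
Markov's inequality gives $\PP(\Omega^c)\lesssim\delta^{1/8}$. On $\Omega$, identity \eqref{eq:par} shows that $I-L$ is invertible and $\|(I-L)^{-1}\|_\phi\le2\delta^{-1/4}$. By Lemma \ref{lem:exp}, $\xi(y)=(I-L)^{-1}PMy$. Thus $M$ is nonsingular and \eqref{eq:res} holds. Finally, $M$ is continuous in $\zeta$ and equals $I$ at $\zeta=0$, so it is positive definite throughout.
\end{proof}

\subsection{Adding the signal}\label{sec:signal}

\begin{lemma}\label{lem:comp}
There are random variables $\eta_a\ge0$, each a function of row $a$ of $w$, such that $\Xi(\eta)\lesssim\delta$ and, for all $\zeta\in[-1,1]$,
\[
\diag\big(\tfrac12\zeta^2m-\eta\big)\ \preceq\ M(\zeta x)+\zeta h-M\ \preceq\ \diag(2m+\eta).
\]
\end{lemma}

\begin{proof}
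Call the middle matrix $\Delta$. Write $s/(1-s^2)=s+s^3/(1-s^2)$ and $s^2/(1-s^2)=s^2+s^4/(1-s^2)$. On $[-\theta,\theta]$, both remainders have derivative at most $4N^2s^2$ in modulus. Put
\[
U_a=2\sum_{b\ne a}h_{ab}w_{ab},\qquad T_a=8N^2\sum_{b\ne a}|h_{ab}|(x_{ab}^2+w_{ab}^2).
\]
Since $x_{ab}=h_{ab}+w_{ab}$ for $a\ne b$, the matrix $\Delta$ differs from the diagonal matrix with entries $\zeta h_{aa}+\zeta^2(m_a-h_{aa}^2+U_a)$ by a symmetric matrix whose $a$th absolute row sum is at most $\zeta^2T_a$. Let $Z_a=|U_a|+|T_a-\E T_a|$. Diagonal dominance gives
\[
\pm\big(\Delta-\zeta^2\diag(m)\big)\preceq\diag\big(|\zeta h_{aa}|+\phi_a^2+\zeta^2\E T_a+\zeta^2Z_a\big).
\]

Let $p_a=(VV^T)_{aa}$. Then $\sum_ap_a=K$, and $h=hVV^T$ implies $h_{ab}^2\le m_ap_b$. Using also $|h_{aa}|\le\phi_a$, we obtain
\begin{align*}
|\zeta h_{aa}|&\le\zeta^2m_a/8+\min\{\phi_a,2p_a\},\\
\E T_a&\le16N^2\phi_a\sqrt{Nm_a}\le m_a/8+512N^5\phi_a^2,\\
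Z_a&\le m_a/4+Y_a,\qquad\text{where }Y_a=(Z_a-m_a/4)_+ .
\end{align*}
The matrix inequalities of the lemma thus hold with
\[
\eta_a=513N^5\phi_a^2+\min\{\phi_a,2p_a\}+Y_a .
\]

It remains to bound $\Xi(\eta)$. We have $\E\sum_bw_{ab}^2\phi_b/\phi_a\le N$. So the two deterministic terms contribute $\lesssim\sum_a(\phi_a^4+\phi_ap_a)\lesssim\delta$.

Both $U_a$ and $T_a-\E T_a$ are sums over $b$ of independent centered variables. The $b$th one has modulus $\lesssim|h_{ab}|/R$ and variance $\lesssim h_{ab}^2\phi_a\phi_b$. Put
\[
s_a=\sum_bh_{ab}^2\phi_a\phi_b\le\min\{\delta\phi_am_a,\ N\phi_a^2\}.
\]
If $m_a=0$ then $Y_a=0$. Otherwise $Y_a^2\le4Z_a^3/m_a$, and Rosenthal's inequality gives
\[
\E Y_a^2\lesssim\frac{s_a^{3/2}}{m_a}+\sum_b\frac{|h_{ab}|^3\phi_a\phi_b}{Rm_a}\lesssim\delta\phi_a^2+\frac1R\sum_bp_b|h_{ab}|\phi_a\phi_b .
\]
Since $\sum_a|h_{ab}|\phi_a\le\sqrt{Nm_b}$ and $\sqrt{m_b}/R\le\delta^2$, it follows that $\sum_a\E Y_a^2\lesssim\delta$.

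Finally, replacing $w_{ab}$ by an independent copy changes $Y_a$ by $\lesssim|h_{ab}|/R$. Hence
\[
\E Y_a^2w_{ab}^2\lesssim\phi_a\phi_b\big(\E Y_a^2+h_{ab}^2/R^2\big).
\]
Multiplying by $\phi_b/\phi_a$ and summing gives a total $\lesssim\sum_a\E Y_a^2+\sum_b\phi_b^2m_b/R^2\lesssim\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}\label{sec:gen}
We first show that, outside an event of probability $\lesssim\delta^{1/8}$, the matrix $M$ is positive definite and
\begin{equation}\label{eq:good}
\diag(\eta)\preceq M/N,\qquad\|V^TM^{-1}V\|\le1+1/N\qquad\text{for all }\zeta .
\end{equation}
On $\Omega$, inequality \eqref{eq:res} gives
\[
\rho\big(M^{-1}\diag(\eta)\big)\le\|M^{-1}\diag(\eta)\|_\phi\le2\delta^{-1/4}\|P\diag(\eta)\|_\HS .
\]
By Lemmas \ref{lem:mom}(e) and \ref{lem:comp}, the supremum of the right side has expectation $\lesssim\delta^{1/4}$. Markov's inequality gives the first part of \eqref{eq:good}.

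For unit vectors $u,v$, Lemma \ref{lem:exp} gives $u^TM^{-1}v=u^TPv+u^TL\,\xi(M^{-1}v)$. By \eqref{eq:res}, Lemma \ref{lem:mom}(b,c) and the Cauchy--Schwarz inequality,
\[
\E\big[\mathbf 1_\Omega\sup|u^TM^{-1}v-u^Tv|\big]\lesssim\delta^{3/4}.
\]
Applying this to the $K^2\le N^2$ pairs of columns of $V$ gives the second part.

\emph{Proof of (i).} Let $\zeta=\pm R/r$. Then $\zeta x=\pm X/r$, $\zeta^2m_a=q_a/r^2$, and $\zeta h$ has nonzero eigenvalues $\pm d_k/r$. By Lemma \ref{lem:comp} and \eqref{eq:good},
\[
M(\zeta x)-\tfrac12\zeta^2\diag(m)\succeq(1-1/N)M-\zeta h .
\]
Let $y\ne0$ be orthogonal to the eigenvectors with $\pm d_k>(1-\ep)r$. Then
\[
\zeta\,y^Thy\le(1-\ep)\|V^Ty\|^2\le(1-\ep)(1+1/N)\,y^TMy<(1-1/N)\,y^TMy .
\]
So the matrix in (i) is positive definite on a subspace of codimension $K_\pm((1-\ep)r)$.

\emph{Proof of (ii).} Let $\Psi$ be the $n\times K$ matrix with columns $y^v$, as $v$ runs over the columns of $V$, and put $Q=V^T\Psi$. Lemma \ref{lem:exp}, applied to $y^v$, gives
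\[
(y^u)^TMy^v=u^TPv-u^TL\,\xi(y^v).
\]
By Lemma \ref{lem:mom}(b--d) and Markov's inequality, outside an event of probability $\lesssim\delta+\mu/\kappa$ we have, for all $\zeta$,
\[
\|Q-I\|\le1/N,\qquad\|\Psi^TM\Psi-I\|\le1/N,\qquad\|\Psi^T\diag(m)\Psi\|\le\kappa/8 .
\]
Lemma \ref{lem:comp} and \eqref{eq:good} give $M(\zeta x)\preceq(1+1/N)M+2\diag(m)-\zeta h$. Since $V^T\Psi Q^{-1}=I$,
\[
(\Psi Q^{-1})^TM(\zeta x)\Psi Q^{-1}\preceq\frac{(1+1/N)^2+\kappa/4}{(1-1/N)^2}\,I\mp\frac{\diag(d_1,\dots,d_K)}r .
\]
The scalar factor is at most $1+\kappa$, because $N\ge\max\{20,20/\kappa\}$. Hence $M(\zeta x)$ is negative definite on a subspace of dimension $K_\pm((1+\kappa)r)$. \qed

\subsection{Proof of Theorem \ref{thm:size}}
We first specialize Theorem \ref{thm:general} to the network model. Nodes whose row of $H$ vanishes are almost surely isolated and can be deleted. Take $\Sigma=H$ and $\vartheta_i^2=\sum_k|d_k|V_{ik}^2$. Conditions \ref{c1} and \ref{c2} hold, the last inequality by Cauchy--Schwarz. Moreover $\|\vartheta\|^2\le Kd_1$, $\vartheta_i^4\le q_i$ and $\sum_iq_i^2\le qKd_1^2$. So, for $R\ge(1+\ep)\max\{1,\sqrt{d_1}\}$,
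\begin{equation}\label{eq:net}
N\le2K+20/\ep,\qquad\delta=q^{1/4}/R,\qquad\mu\le2\sqrt K\,q/R^2 .
\end{equation}
From now on we apply Theorem \ref{thm:general} with margin $\ep'=\ep/20$, and $\lesssim$ hides a factor $(2K/\ep)^C$.

Let $s=\min\{1,\sqrt q\}$ and $R_j=(1+\ep)r_0(1+\ep')^j$ for $j\ge0$. Let $A_j$ be the event that $\hat r<R_{j+1}$ and that $\widehat K(r)>K$ for some $r\in[R_j,R_{j+1})$. The event in the theorem is contained in $\bigcup_jA_j$. It suffices to prove
\begin{equation}\label{eq:Aj}
\PP(A_j)\lesssim(s/R_j)^{1/16},
\end{equation}
and then sum the geometric series. Fix $j$ and write $R=R_j$.

\emph{Step 1: rescaling the hubs.} By Brouwer's theorem on $[0,1]^n$, there is $g\in(0,1]^n$ with
\[
g_a=\Big(1+\frac1{8R^2}\sum_bH_{ab}^2g_b\Big)^{-1}\qquad\text{for all }a .
\]
Let $G=\diag(g)$, $X'=G^{1/2}XG^{1/2}$ and $H'=G^{1/2}HG^{1/2}$. This is again a network model of rank $K$. Its squared row norms are $q_a'=8R^2(1-g_a)$, and also $q_a'\le q_a$. Hence, whatever $H$ is,
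\begin{equation}\label{eq:qprime}
q'=\max_aq_a'\le8s^2R^2 .
\end{equation}

\emph{Step 2: a deterministic comparison.} The Bethe--Hessian is the identity plus one $2\times2$ block for each edge. For an edge of weight $t$ with $0<|t|<1$, this block is
\[
F(t)=-(I_2+J/t)^{-1},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Let $\Gamma$ be a diagonal $2\times2$ matrix with diagonal entries in $(0,1]$. For $u\in[0,1]$, the matrix $\Gamma_u=\Gamma+u(I_2-\Gamma)+J/t$ has negative determinant. The derivative of $-\Gamma_u^{-1}$ in $u$ is $\Gamma_u^{-1}(I_2-\Gamma)\Gamma_u^{-1}\succeq0$. Therefore
\[
F(t)\succeq-(\Gamma+J/t)^{-1}=\Gamma^{-1/2}F\big(t\sqrt{\det\Gamma}\big)\Gamma^{-1/2}.
\]
Use this with $\Gamma=\diag(g_a,g_b)$ on each edge $ab$, and sum. For $R\le r\le2R$ we get
\begin{equation}\label{eq:mono}
G^{1/2}M(\pm X/r)G^{1/2}\succeq M(\pm X'/r)-(I-G)\succeq M(\pm X'/r)-\frac{\diag(q_1',\dots,q_n')}{2r^2}.
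\end{equation}

\emph{Step 3: two cases.} Let $\lambda=\|H'\|$, a deterministic number.

Suppose first that $(1+\ep')\sqrt\lambda\le R$. Apply Theorem \ref{thm:general}(i) to $X'$. By \eqref{eq:net} and \eqref{eq:qprime}, $\delta\le2(s/R)^{1/2}$. So, outside an event of probability $\lesssim(s/R)^{1/16}$, the two matrices on the right of \eqref{eq:mono} have at most $K$ nonpositive eigenvalues in total, for all $r\ge R$. By \eqref{eq:mono} and Sylvester's law of inertia, $\widehat K(r)\le K$ on $[R,2R]$. This proves \eqref{eq:Aj} in the first case.

Suppose instead that $(1+\ep')\sqrt\lambda>R$. We show that $\hat r$ is then unlikely to be below $R_{j+1}$. We have $\sqrt\lambda>(1+\ep)/(1+\ep')\ge(1+\ep')(1+2\ep')$. Thus $R'=\lambda/(1+2\ep')$ satisfies
\[
R'\ge(1+\ep')\max\{1,\sqrt\lambda\},\qquad R'\ge R^2/(1+\ep')^4\ge R^2/2 .
\]
Apply Theorem \ref{thm:general}(ii) to $X'$, with $R'$ in place of $R$ and $\kappa=\ep'$. By \eqref{eq:net} and \eqref{eq:qprime}, $\delta\lesssim(s/R)^{1/2}$ and $\mu\lesssim(s/R)^2$. The largest eigenvalue of $H'$ is $\lambda>(1+\ep')R'$. So, outside an event of probability $\lesssim(s/R)^{1/16}$, the matrix $M(X'/R')$ has a negative eigenvalue.

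Since $M(X'/r)\to I$ as $r\to\infty$, this matrix is then singular for some $r>R'$. By \eqref{eq:IB} and monotonicity of the spectral radius of nonnegative matrices, $\rho(B(X))\ge\rho(B(X'))>R'$. Hence
\[
\hat r\ge(1+\ep)R/(1+\ep')^2\ge(1+\ep')R=R_{j+1},
\]
and $A_j$ does not occur. This proves \eqref{eq:Aj} in the second case. \qed

\subsection{Proof of Theorem \ref{thm:power}}
We may assume $\chi\le\tau^2$, since otherwise the claim is trivial. Apply Theorem \ref{thm:general} with margin $\ep'$, with $R=(1+\ep')\tau$, and with $\kappa/4$ in place of $\kappa$. By \eqref{eq:net}, $\delta\le(\chi/\tau^2)^{1/4}$ and $\mu\lesssim\chi$. So both conclusions hold with the required probability, and
\begin{equation}\label{eq:sand}
K_\pm((1+\kappa/4)r)\le\nu_\pm(r)\le K_\pm((1-\ep')r)\qquad\text{for all }r\ge R .
\end{equation}
It remains to locate $\hat r$.

By part (i), $M(X/r)$ is positive definite for all $r>\tau^2/(1-\ep')$. By the Perron--Frobenius theorem, $\rho(B(X))$ is an eigenvalue of $B(X)$. Hence \eqref{eq:IB} gives $\rho(B(X))\le\tau^2/(1-\ep')$, and so $\hat r\le(1+\ep)(1+\ep')\tau$.

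Next we claim that $\hat r\ge(1+\ep)\tau/(1+4\ep')$. This is immediate if $\tau=r_0$ or $\tau\le1+4\ep'$. Otherwise $\sqrt{d_1}=\tau>1+4\ep'$, and we apply part (ii) again with $R'=d_1/(1+2\ep')\ge R$ and $\kappa=\ep'$. Now $\mu\lesssim\chi/\tau^2$. Outside an event of probability $\lesssim(\chi/\tau^2)^{1/32}$, the matrix $M(X/R')$ has a negative eigenvalue. As in Step 3 above, $\rho(B(X))>R'$, and the claim follows.

The two bounds imply $\hat r\ge\tau/(1-\ep')\ge R$ and $(1+\kappa/4)\hat r\le(1+2\kappa)\tau$. Taking $r=\hat r$ in \eqref{eq:sand} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
Let $b=\lfloor n/K_0\rfloor$. Let $H^0$ equal $d/b$ on $K_0$ disjoint diagonal blocks of size $b$, and zero elsewhere. Let $\sigma$ have independent uniform signs on the first block and zeros elsewhere. Put $\lambda=\sqrt{\beta d}$ and $H^\sigma=H^0+(\lambda/b)\sigma\sigma^T$. For large $n$ these are positive semidefinite probability matrices with entries tending to zero, so $q/d_1\to0$.

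The mean $\bar\sigma$ of the signs tends to zero in probability. The two leading eigenvalues of the first block have sum $d+\lambda$ and product $d\lambda(1-\bar\sigma^2)$. Thus $H^\sigma$ has the stated rank and eigenvalues on a set of $\sigma$ whose probability tends to one.

Let $\Lambda$ be the likelihood ratio of the mixture over $\sigma$ against $H^0$, and put $u=\beta/(b-d)$. With independent uniform signs $\iota_1,\dots,\iota_b$,
\[
\E_0\Lambda^2=\E\prod_{i<j}(1+u\iota_i\iota_j)\le\E\exp\Big\{\frac u2\Big(\sum_i\iota_i\Big)^2\Big\}\le(1-bu)^{-1/2}\to(1-\beta)^{-1/2}.
\]
By the Cauchy--Schwarz inequality, tests with vanishing type I error have vanishing average power. Their power therefore vanishes along some sequence of $\sigma$ in the set above. \qed

\end{document}
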